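# Non-Classifiability of Algebraic Kolmogorov Actions up to Isomorphism

Claude

*Autonomous unpublished manuscript*

**Abstract.** An action of $\mathbb Z^d$ by automorphisms of a compact abelian group is Bernoulli as soon as it has completely positive entropy. Such actions are therefore classified by their entropy. We show that both statements fail for amenable groups. There is a subgroup shift of finite type over a finitely generated metabelian group that has completely positive entropy and is not Bernoulli. For amenable groups $\Gamma$ without nontrivial finite normal subgroups, we determine exactly when completely positive entropy implies the Bernoulli property for actions on pro-$p$ groups. This happens if and only if the ranks of the nonzero elements of $\mathbb F_p\Gamma$ are bounded away from zero. For the lamplighter group, isomorphism of algebraic actions with completely positive entropy is not a Borel relation, even at a fixed finite entropy.

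## 1. Introduction

Von Neumann's isomorphism problem asks for a classification of measure-preserving systems. Its best known positive answer is Ornstein's classification of Bernoulli shifts by entropy, which Ornstein and Weiss [OW] extended to all countably infinite amenable groups. The next class to consider is that of the Kolmogorov systems, that is, the systems with *completely positive entropy* (c.p.e.): every nontrivial factor has positive entropy.

Ornstein [Or] found a Kolmogorov automorphism that is not Bernoulli. Building on the work of Foreman, Rudolph and Weiss [FRW], Gerber and Kunde [GK1] showed that isomorphism of Kolmogorov automorphisms is a complete analytic relation, and that requiring smoothness does not help. They later obtained the same conclusion for mixing systems of zero entropy [GK2].

There is one classical setting in which these difficulties have never appeared. An *algebraic action* is an action of a countable group by automorphisms of a compact metrizable abelian group, equipped with Haar measure. Katznelson [Ka] proved that ergodic toral automorphisms are Bernoulli. Lind [Ln] and Miles and Thomas [MT] extended this to all compact abelian groups. Rudolph and Schmidt [RS] proved that every c.p.e. algebraic action of $\mathbb Z^d$ is Bernoulli.

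Much of the entropy theory of algebraic actions has since been carried over to amenable groups [Li, CL, KL], and special families have been shown to be Bernoulli [Ha, LS]. This leaves two questions.

- Is every c.p.e. algebraic action of an amenable group Bernoulli?
- If not, can these actions be classified up to isomorphism?

To our knowledge both have been open. The non-Bernoulli c.p.e. actions of amenable groups in [Ho, DGRS] are not algebraic. The algebraic examples of Austin, Bowen and Shriver [ABS], which come from error-correcting codes, are actions of non-amenable groups.

We answer both questions negatively. The first answer is negative even for actions defined by three local linear equations. We also identify the obstruction in the zero-dimensional case. It is the existence of group ring elements of arbitrarily small rank, the same feature of the lamplighter group that underlies the work of Grigorchuk and Żuk [GZ] on Atiyah's problem.

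Several ideas come from elsewhere. The Fourier correspondence between wreath products and percolation in Section 4 is that of [GZ, LNW, Au]. The rank function goes back to Elek [El]. In Section 7, the use of trees follows [FRW, GK1], the passage from trees to torsion modules follows Friedman and Stanley [FS], and one step resembles the linearity test of [BLR].

All our counterexamples use torsion in the acting group. We do not settle the first question for connected groups acted on by a torsion-free group such as the Heisenberg group, nor for principal actions over $\mathbb Z\Gamma$.

## 2. Statement of Results and Outline of Proofs

Throughout, $\Gamma$ is a countably infinite amenable group and $p$ is a prime. If $A$ is a compact metrizable abelian group, $\Gamma$ acts on $A^\Gamma$ by $(\gamma x)(g)=x(\gamma^{-1}g)$. A *group shift* is a closed invariant subgroup of $A^\Gamma$ with its Haar measure. It has *finite type* if it is defined by the translates of a condition on finitely many coordinates. We count the trivial action as Bernoulli.

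### 2.1. Failure of the Bernoulli property

**Theorem A.** *Let $p$ be odd, and let $\Gamma=(\mathbb Z/2)^N\wr\mathbb Z^2$ with $N$ sufficiently large. There is a group shift of finite type in $\mathbb F_p^\Gamma$ that is c.p.e. and not Bernoulli.*

The example is built from the clusters of a subcritical percolation. Its finite clusters approximate it in distribution and in entropy. A second, supercritical percolation prevents them from approximating it in the $\bar d$ distance.

Without the finite type condition, there are many examples over many groups. Let $\mathbb T=\mathbb R/\mathbb Z$.

**Theorem B.** *Suppose that one of the following holds:*

*(a) $\Gamma$ contains an infinite direct sum of nontrivial finite groups;*

*(b) $\Gamma$ has finite subgroups of arbitrarily large order, and no nontrivial finite normal subgroup.*

*Let $A=\mathbb F_p$ or $\mathbb T$. There are c.p.e. group shifts $X_\sigma\subseteq A^\Gamma$, $\sigma\in\{0,1\}^{\mathbb N}$, connected if $A=\mathbb T$, such that any one probability-preserving action of $\Gamma$ has $X_\sigma$ as a factor for only countably many $\sigma$.*

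In particular, all but countably many of the $X_\sigma$ are not Bernoulli, and they fall into a continuum of isomorphism classes.

### 2.2. The exact criterion

We write points of $\mathbb F_p^\Gamma$ as formal sums over $\Gamma$, so that the shift is left multiplication. For $a\in\mathbb F_p\Gamma$, the set $\mathbb F_p^\Gamma a$ is a group shift. Its entropy divided by $\log p$ is the *rank* $\operatorname{rk}(a)$.

**Theorem C.** *Suppose that $\Gamma$ has no nontrivial finite normal subgroup. The following are equivalent:*

*(i) every c.p.e. algebraic action of $\Gamma$ on a pro-$p$ group is Bernoulli;*

*(ii) the positive entropies of algebraic actions of $\Gamma$ on pro-$p$ groups are bounded away from zero;*

*(iii) $\inf\{\operatorname{rk}(a):0\ne a\in\mathbb F_p\Gamma\}>0$.*

An element that is not a zero divisor has rank one. So over a torsion-free amenable group, a zero-dimensional counterexample would produce a zero divisor in some $\mathbb F_p\Gamma$.

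**Corollary C.** *Let $\Gamma$ be elementary amenable with no nontrivial finite normal subgroup. All c.p.e. algebraic actions of $\Gamma$ on zero-dimensional groups are Bernoulli if and only if the orders of the finite subgroups of $\Gamma$ are bounded.*

### 2.3. Non-classifiability

Let $\mathcal Trees$ be the space of nonempty trees on $\mathbb N$. The trees with an infinite branch form a complete analytic set [Ke, §27]. We give the set of group shifts in $(\mathbb F_p^{\mathbb N})^\Gamma$ the Hausdorff topology. Let $\mathcal K$ be the subset of those in which the finitely supported points are dense. Its members are c.p.e. by Lemma 1 below.

**Theorem D.** *Let $\Gamma$ be $\bigoplus_{\mathbb N}\mathbb Z/p$ or the lamplighter group $(\mathbb Z/p)\wr\mathbb Z$. There are continuous maps $\Phi_1,\Phi_2:\mathcal Trees\to\mathcal K$, whose values all have the same finite entropy, such that:*

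*(a) if $\mathcal T$ has an infinite branch, then $\Phi_1(\mathcal T)$ and $\Phi_2(\mathcal T)$ are measurably isomorphic;*

*(b) otherwise, $\Phi_2(\mathcal T)$ is not a measurable factor of $\Phi_1(\mathcal T)$.*

Measurable isomorphism is an analytic relation. The set $\mathcal K$ is Borel, since a group shift belongs to it exactly when each finite pattern occurring in it occurs in a point supported in some finite set. We obtain the following.

**Corollary D.** *For these groups, the set of isomorphic pairs in $\mathcal K\times\mathcal K$ is complete analytic, and hence is not Borel.*

For Theorem D we attach a group shift to each torsion $\mathbb F_p[t]$-module. The main step shows that a measurable factor map between two such shifts induces a map between the modules that commutes with $t$.

## 3. Preliminary material

### 3.1. Entropy

Fix a two-sided Følner sequence $(F_n)$. For a group shift $X$, let $\mu_X$ be its Haar measure, $h(X)$ its entropy, and $X_W$ its projection to a finite set $W\subset\Gamma$. The $W$-marginal of $\mu_X$ is the Haar measure of $X_W$. If the alphabet is finite, then $h(X)=\lim|F_n|^{-1}\log|X_{F_n}|$.

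We use the following known results.

**(F1)** Factors and inverse limits of Bernoulli actions are Bernoulli, and Bernoulli actions are c.p.e. [OW].

**(F2)** If $Y$ is a closed invariant subgroup in an algebraic action $X$, then $h(X)=h(Y)+h(X/Y)$ [Li].

**(F3)** Entropy is upper semicontinuous on the invariant measures of a finite-alphabet shift [KL].

### 3.2. The $\bar d$ distance

Let $A=\mathbb F_p$ or $\mathbb T$, with its usual invariant metric $|\cdot|$ scaled to have diameter one (the discrete metric on $\mathbb F_p$). For invariant measures $\mu,\nu$ on $A^\Gamma$, let $\bar d(\mu,\nu)$ be the minimum of $\mathbb E|x(e)-y(e)|$ over all invariant couplings. We write $\bar d(X,Y)$ for $\bar d(\mu_X,\mu_Y)$. This is a metric with the following properties.

**(D1)** It is weakly lower semicontinuous, by compactness of the set of couplings. Hence, if $\bar d(\mu,\nu)>c$, there is a finite $W$ such that the same inequality holds for all invariant measures with the same $W$-marginals as $\mu$ and $\nu$.

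**(D2)** If the $F_n$-marginals of $\mu$ and $\nu$ can be coupled with expected distance at most $\varepsilon+o(1)$ per site, then $\bar d(\mu,\nu)\le\varepsilon$. To see this, extend the couplings to $\Gamma$, average them over $F_n$, and take a limit.

**(D3)** The measures on $A^\Gamma$ that are factors of one given action form a $\bar d$-separable set. This is because the $A$-valued observables of the action are separable in mean.

**(D4)** Bernoulli measures on $\mathbb F_p^\Gamma$ are finitely determined [OW]. That is, if $\mu$ defines a Bernoulli action and ergodic measures $\mu_n$ converge to $\mu$ weakly and in entropy, then $\bar d(\mu_n,\mu)\to0$.

### 3.3. A criterion for completely positive entropy

The next lemma is a form of the known relation between homoclinic points and entropy [CL]. We include the short proof.

**Lemma 1.** *A group shift $X$ in which the finitely supported points of finite order are dense is c.p.e.*

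*Proof.* Let $0<\mu_X(B)<1$. By density, $B$ is not almost everywhere invariant under translation by some finitely supported $a\in X$ of finite order. Let $x$ have law $\mu_X$, and let $t,t_1,t_2,\dots$ be independent of $x$ and of each other, uniform modulo the order of $a$. Then
$$c=H\big(1_B(x+ta)\mid x\big)>0.$$
Choose $\varepsilon<1/4$ so that the binary entropy of $2\varepsilon$ is less than $c/2$. Approximate $B$ within $\varepsilon$ by a set depending on a finite set $E\supseteq\operatorname{supp}a$.

Choose $\gamma_1,\dots,\gamma_N\in F_n$ with the sets $\gamma_iE$ disjoint and $N\ge|F_n|/|E|^2$. The point $x'=x+\sum t_i\gamma_ia$ has law $\mu_X$. Put
$$u_i=1_B(\gamma_i^{-1}x'),\qquad v_i=1_B(\gamma_i^{-1}x+t_ia).$$
The two arguments agree on $E$, so $\mathbb P(u_i\ne v_i)\le2\varepsilon$. Given $x$, the $v_i$ are independent. Therefore
$$H(u_1,\dots,u_N)\ge H(v_1,\dots,v_N\mid x)-\sum_iH(v_i\mid u_i)\ge Nc/2 .$$
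So the factor generated by $B$ has entropy at least $c/(2|E|^2)$. ∎

## 4. Proof of Theorem A

### 4.1. Fourier description

Fix $r$ so large that, for site percolation on $\mathbb Z^2$ with parameter $1-2^{-r}$, the origin lies in an infinite cluster with probability $\theta>0$. Put
$$D=(\mathbb Z/2)^r,\qquad G=(\mathbb Z/2)^2\times D,\qquad\Lambda=\bigoplus_{\mathbb Z^2}G,\qquad\Gamma=\Lambda\rtimes\mathbb Z^2 .$$
The dual of $\Lambda$ is $\Omega=\widehat G^{\mathbb Z^2}$. Let $\mathbb P$ be its Haar probability measure.

By a *charge* we mean a finitely additive $\mathbb F_p$-valued function on the clopen subsets of $\Omega$. Characters take the values $\pm1$, and $p$ is odd. So the formula
$$f(\lambda)=\int\omega(\lambda)\,dm(\omega)$$
is a bijection between charges $m$ and functions $f\in\mathbb F_p^\Lambda$. For a finite box $B\subset\mathbb Z^2$, the restriction of $f$ to $G^B$ and the values of $m$ on the $B$-cylinders determine each other. Translating $f$ by $\lambda$ multiplies $m$ by the function $\omega\mapsto\omega(\lambda)$.

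For a clopen set $U$, let $X_U\subseteq\mathbb F_p^\Lambda$ be the group shift over $\Lambda$ formed by the charges that vanish on all clopen sets disjoint from $U$. Counting $B$-cylinders for large $B$ gives
$$h(X_U)=\mathbb P(U)\log p. \tag{4.1}$$
If $U$ is a union of $B$-cylinders and $f\in X_U$, then $f1_{G^B}\in X_U$. Indeed, its charge spreads the mass of each $B$-cylinder uniformly over that cylinder. Hence finitely supported points are dense in $X_U$.

### 4.2. Construction

Write $\omega(v)=(s(v),d(v))$ with $d(v)\in\widehat D$, and fix a nontrivial character $s_0$ of $(\mathbb Z/2)^2$. Call a site $v$

- *open* if $s(v)=s_0$;
- *closed* if $s(v)$ and $d(v)$ are both trivial;
- *forbidden* otherwise.

A point $x\in\mathbb F_p^\Gamma$ corresponds to a family of charges $(m_v)_{v\in\mathbb Z^2}$ through $x(\lambda v)=\int\omega(\lambda)\,dm_v$. An element of $\Lambda$ multiplies all the $m_v$ by the same function. An element of $\mathbb Z^2$ shifts both the index $v$ and the configuration $\omega$.

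Let $Z$ consist of the families that satisfy the following conditions for all clopen $V$.

**(Z1)** $m_v(V)=0$ if, throughout $V$, the site $v$ is not open or has a forbidden neighbor.

**(Z2)** $m_v(V)=m_{v'}(V)$ if $v,v'$ are neighbors and both are open throughout $V$.

These conditions are $\Gamma$-invariant. The indicator function of a clopen set is a finite linear combination of characters. So the conditions are the translates of three linear equations in finitely many coordinates: one for (Z1), and one for each direction in (Z2). Thus $Z$ is a group shift of finite type.

For a finite connected set $S\subset\mathbb Z^2$, let $U_S$ be the event that all sites of $S$ are open and all other sites adjacent to $S$ are closed. Let $Z_S$ consist of the families with $m_v=m$ for $v\in S$ and $m_v=0$ for $v\notin S$, where $m\in X_{U_S}$. Then $Z_S\subseteq Z$.

**Lemma 2.** *The sum of the groups $Z_S$ is dense in $Z$. Consequently $Z$ is c.p.e.*

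*Proof.* Let $(m_v)\in Z$, and let $B$ be a box. Let $V$ be a cylinder that specifies $\omega$ on $B$ and on its neighbors. By (Z1) and (Z2), the function $v\mapsto m_v(V)$ on $B$ vanishes at the sites that are not open. It is constant on each connected component $S$ of the open sites of $B$. The constant $c_{V,S}$ is zero if $S$ has a forbidden neighbor.

Let $\omega_V$ agree with $V$ on $B$ and be closed outside $B$. If $c_{V,S}\neq0$, then $\omega_V\in U_S$, so the charge $c_{V,S}\delta_{\omega_V}$ defines a point of $Z_S$. The sum $(m'_v)$ of these points, over all $V$ and $S$, satisfies $m'_v(V')=m_v(V')$ for every $v\in B$ and every $B$-cylinder $V'$.

The two points therefore agree on $\{\lambda v:\lambda\in G^B,\ v\in B\}$, and these sets exhaust $\Gamma$. Finitely supported points are dense in each $Z_S$, so Lemma 1 applies. ∎

### 4.3. Proof that $Z$ is not Bernoulli

Let $X\subseteq\mathbb F_p^\Lambda$ be the image of $Z$ under $(m_v)\mapsto m_0$. Suppose that $Z$ is Bernoulli. Then its restriction to $\Lambda$ is Bernoulli, and so is the factor $X$ by (F1). We will contradict (D4).

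Let $B_n=[-n,n]^2$. Let $U_n$ be the union of the $U_S$ with $0\in S\subseteq B_n$, and put $K_n=X_{U_n}$. By Lemma 2, the groups $K_n$ increase and have dense union in $X$. Hence $\mu_{K_n}\to\mu_X$ weakly. Each $K_n$ is ergodic by Lemma 1.

Let $V_n$ be the event that an open path joins $0$ to the complement of $B_n$. A site is open with probability $1/4$, so counting paths gives $\mathbb P(V_n)\le4\cdot3^{n-1}4^{-n}\to0$. Every $U_S$ with $0\in S$ lies in $U_n\cup V_n$. Thus $K_n\subseteq X\subseteq X_{U_n\cup V_n}$, and (4.1) gives $h(K_n)\to h(X)$.

It remains to bound $\bar d(K_n,X)$ from below. We restrict to the subgroup $\Lambda_D=\bigoplus_{\mathbb Z^2}D$. Restricting a function to $\Lambda_D$ pushes its charge forward under $(s,d)\mapsto d$.

Every charge on $\widehat D^{\mathbb Z^2}$ lifts, through $d\mapsto(s_0,d)$, to a charge $m$ carried by the configurations in which all sites are open. The constant family $m_v=m$ belongs to $Z$. So the restriction of $X$ to $\Lambda_D$ is the full shift, whose entropy is $\log p$.

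On the other hand, if $(s,d)\in U_n$, then $d$ is trivial on the outer neighbors of a finite set containing $0$. So $0$ does not lie in an infinite cluster of sites where $d$ is nontrivial. The projection of $U_n$ therefore has probability at most $1-\theta$. By the analogue of (4.1) for $\Lambda_D$, the restriction of $K_n$ to $\Lambda_D$ has entropy at most $(1-\theta)\log p$.

A $\Lambda$-invariant coupling of $X$ and $K_n$ restricts to a $\Lambda_D$-invariant coupling of these two restrictions. With $\delta=\bar d(K_n,X)$ and $H$ the binary entropy function, Fano's inequality gives
$$\theta\log p\le H(\delta)+\delta\log p .$$
Thus $\delta$ is bounded away from zero, uniformly in $n$. This contradicts (D4) and proves Theorem A. ∎

## 5. Proof of Theorem B

Let $R=\mathbb F_p$ if $A=\mathbb F_p$, and $R=\mathbb Z$ if $A=\mathbb T$. Call a group shift in $A^\Gamma$ *finitely generated* if it is the image of a map
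$$\pi:(A^m)^\Gamma\to A^\Gamma,\qquad\pi(w_1,\dots,w_m)=\sum w_ia_i,\qquad a_i\in R\Gamma. \tag{5.1}$$
Finitely supported points of finite order are dense in such a group, and it is connected if $A=\mathbb T$.

### 5.1. Small subgroups that are locally large

**Definition 3.** The pair $(\Gamma,A)$ is *thin* if, for every finite $W\subset\Gamma$ and $\delta>0$, there is a finitely generated $Y$ with the following two properties:

- $Y_W=A^W$;
- $\mu_Y$ is within $\bar d$-distance $\delta$ of the law of a finite-valued process of entropy at most $\delta$.

**Lemma 4.** *The pair $(\Gamma,A)$ is thin under either hypothesis of Theorem B. The pair $(\Gamma,\mathbb F_p)$ is also thin if $\Gamma$ has no nontrivial finite normal subgroup and condition (iii) of Theorem C fails.*

*Proof.* For a finite subgroup $H$, let $a_H$ be the sum of its elements. Then $A^\Gamma a_H$ consists of the functions that are constant on left cosets of $H$. If $A=\mathbb F_p$, its entropy is $(\log p)/|H|$. If $A=\mathbb T$, rounding to multiples of $1/n$ moves each value by at most $1/n$ and gives a process of entropy at most $(\log n)/|H|$.

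Under hypothesis (a), there are arbitrarily large $H$ with $H\cap W^{-1}W=\{e\}$. We take $Y=A^\Gamma a_H$.

Now suppose that $\Gamma$ has no nontrivial finite normal subgroup. By Connell's theorem [Co], the ring $R\Gamma$ is prime. That is, if $a,b\neq0$, then $agb\ne0$ for some $g\in\Gamma$.

Fix $a\ne0$. The characters of $A^W$ are given by $x\mapsto(xb)(e)$, where $b\in R\Gamma$ is supported in $W^{-1}$. Such a character vanishes on $A^\Gamma ag$ exactly when $agb=0$. The kernels of the maps $b\mapsto agb$ have trivial intersection, so by counting dimensions at most $|W|$ of them already do. Hence there is a sum
$$Y=\sum_iA^\Gamma ag_i,$$
with at most $|W|$ terms, such that $Y_W=A^W$.

The measure $\mu_Y$ is the law of a sum of independent points of the summands, each of which is a right translate of $A^\Gamma a$. Under hypothesis (b), take $a=a_H$. If $A=\mathbb T$, round each summand, choosing first $n$ and then $H$ large. If (iii) fails, take $a$ with $|W|\operatorname{rk}(a)\log p\le\delta$. ∎

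**Lemma 5.** *Suppose that $(\Gamma,A)$ is thin. Let $K\subseteq X$ be finitely generated, let $W$ be finite, and let $\eta>0$. There is a finitely generated $Y\subseteq X$ with*
$$Y_W=X_W,\qquad\bar d(X,K+Y)\ge\bar d(X,K)-\eta .$$

*Proof.* Write $X$ as the image of $\pi$, as in (5.1). Choose a finite set $E$ such that $\pi(w)(g)$ depends only on $w|_{gE}$. Take $Y_0$ from Definition 3 for the set $WE$ and a small $\delta$, and put $Y=\pi(Y_0^m)$. Then $Y_W=X_W$.

We can construct jointly stationary $x,\kappa,w,w'$ as follows.

- The laws of $x$, $\kappa$ and $w$ are the Haar measures of $X$, $K$ and $Y_0^m$.
- The pair $(x,\kappa+\pi(w))$ realizes $\bar d(X,K+Y)$.
- The process $w'$ is finite-valued, has entropy at most $m\delta$, and is within mean distance $\delta$ of $w$ in each component.

Put $z=x-\pi(w')\in X$. With a constant $C$ depending only on $\pi$,
$$\mathbb E|z(e)-\kappa(e)|\le\bar d(X,K+Y)+C\delta. \tag{5.2}$$

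Let $F=F_n$. Relative entropy with respect to the Haar measure of $X_F$ is convex and invariant under translation. So the relative entropy of the law of $z|_F$ is at most
$$I(x|_F;w'|_{FE})\le H(w'|_{FE})\le(m\delta+o(1))|F| .$$
Pull the density of this law back through the surjection $(A^m)^{FE}\to X_F$. This gives a law on a product space with the same relative entropy.

Marton's inequality [Ma] states that a law with relative entropy $D$ with respect to a product measure on $N$ sites can be coupled to it with at most $\sqrt{ND/2}$ expected disagreements. Each site influences at most $|E|$ coordinates of the image. By (D2), the law of $z$ is within $\bar d$-distance $|E|\sqrt{m\delta/2}$ of $\mu_X$. Together with (5.2), this gives
$$\bar d(X,K)\le\bar d(X,K+Y)+C\delta+|E|\sqrt{m\delta/2}.$$
Choose $\delta$ small. ∎

### 5.2. The Cantor scheme

**Proposition 6.** *The conclusion of Theorem B holds whenever $(\Gamma,A)$ is thin.*

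*Proof.* Call a pair $(K,X)$ of finitely generated group shifts *separated* if $K\subseteq X$ and $\bar d(X,K)>1/4$. The pair $(\{0\},A^\Gamma)$ is separated.

We first split a separated pair $(K,X)$ in two, given a finite set $W$. By (D1), we may enlarge $W$ so that every invariant measure with the $W$-marginal of $\mu_X$ is at distance greater than $1/4$ from $\mu_K$.

By Lemma 5, there is a finitely generated $X'$ with $K\subseteq X'\subseteq X$ and $X'_W=X_W$ such that $(X',X)$ is separated. By the choice of $W$, the pair $(K,X')$ is separated too. A second application of Lemma 5 gives $K'$ with $K\subseteq K'\subseteq X'$ and $K'_W=X_W$ such that $(K',X')$ is separated.

We take $(X',X)$ and $(K',X')$ as the children of $(K,X)$. All their groups lie between $K$ and $X$ and have the $W$-projection of $X$. Their larger groups, $X$ and $X'$, are at distance greater than $1/4$.

Starting from $(\{0\},A^\Gamma)$, this defines pairs $(K_s,X_s)$ for all finite binary words $s$. To split the pairs of level $n$, use a finite set $W_n$, with $W_n\uparrow\Gamma$. Choose $W_n$ so large that (D1) applies, with $c=1/4$, to the larger groups of each two siblings of level $n$.

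Let $X_\sigma$ be the closure of $\bigcup_nK_{\sigma|n}$. It is c.p.e. by Lemma 1, and it is connected if $A=\mathbb T$. Since $K_{\sigma|n+1}\subseteq X_\sigma\subseteq X_{\sigma|n}$, it has the same $W_n$-projection as $X_{\sigma|n}$. Hence $\bar d(X_\sigma,X_{\sigma'})>1/4$ whenever $\sigma\ne\sigma'$. Now apply (D3). ∎

Theorem B follows from Lemma 4 and Proposition 6.

## 6. Proof of Theorem C

If (iii) fails, then Lemma 4 and Proposition 6 give c.p.e. group shifts in $\mathbb F_p^\Gamma$ that are not factors of the Bernoulli shift on $[0,1]^\Gamma$. So (i) implies (iii).

For the other implications, note that an algebraic action on a pro-$p$ group is an inverse limit of group shifts over finite abelian $p$-groups. These correspond to the finitely generated submodules of its dual.

**Lemma 7.** *Let $X\subseteq A^\Gamma$ be a group shift, with $A$ finite, and let $\delta>0$. There is a group shift $Z\supseteq X$ with $h(Z)<h(X)+\delta$ such that the closure $K$ of its finitely supported points satisfies $h(K)=h(Z)$.*

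*Proof.* For a finite set $E$, let $Z=\{z:(\gamma z)|_E\in X_E\text{ for all }\gamma\}$. By (F3), we have $h(Z)<h(X)+\delta$ if $E$ is large.

Let $\partial F_n$ be the union of the sets $gE$ that meet both $F_n$ and its complement. If $z\in Z$ vanishes on $\partial F_n$, then $z1_{F_n}\in Z$. The points that vanish on $\partial F_n$ form a subgroup of index at most $|A|^{|\partial F_n|}$. Hence $|K_{F_n}|\ge|Z_{F_n}|\,|A|^{-|\partial F_n|}$, and $|\partial F_n|=o(|F_n|)$. ∎

*Proof that (iii) implies (ii).* Suppose that some action on a pro-$p$ group has entropy in $(0,\delta)$. Then so does some group shift over a finite abelian $p$-group. By Lemma 7, there is a group shift $Z$ with $h(Z)<\delta$ that contains a nonzero finitely supported point.

Multiplying this point by a power of $p$, we may assume that it has order $p$, and so takes values in a group $\mathbb F_p^m$. Let $a\in\mathbb F_p\Gamma$ be a nonzero component of it. Then $\mathbb F_p^\Gamma a$ is a factor of a subgroup of $Z$. Therefore $\operatorname{rk}(a)\log p<\delta$. ∎

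*Proof that (ii) implies (i).* Let $\delta>0$ be a lower bound for the positive entropies. By (F1), it suffices to treat a c.p.e. group shift $X$ over a finite abelian $p$-group. Take $Z$ and $K$ from Lemma 7. By (F2) and the choice of $\delta$,
$$h(Z/X)=h(Z/K)=0 .$$

Choose finite sets $W_n\uparrow\Gamma$. Let $K_n$ be the closed subgroup generated by the translates of the points of $Z$ supported in $W_n$. It is the image of a full shift under an equivariant homomorphism, so it is Bernoulli.

The entropies $h(K_n)$ are bounded, and each increment is either zero or at least $\delta$. So $h(K_{n+1}/K_n)=0$ for large $n$. A zero-entropy factor of a Bernoulli action is trivial, so $K_{n+1}=K_n$ for large $n$. Thus $K$ is Bernoulli.

The factor $K/(K\cap X)$ of $K$ embeds in $Z/X$, so it has zero entropy and is trivial. Hence $K\subseteq X$. The factor $X/K$ of $X$ embeds in $Z/K$, so it is trivial as well. Therefore $X=K$ is Bernoulli. ∎

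*Proof of Corollary C.* If the orders are unbounded, apply Theorem B.

Suppose that they are bounded. Kropholler, Linnell and Moody [KLM] proved that, for an elementary amenable group with bounded finite subgroups and no nontrivial finite normal subgroup, the group ring over a field has a classical ring of quotients that is a matrix ring over a division ring. Let $l$ be the size of these matrices for $\mathbb F_p\Gamma$. The ring of quotients is two-sided, by the anti-automorphism $g\mapsto g^{-1}$.

Let $a\neq0$. In the matrix ring, $1$ is a sum of $l$ elements of the form $uav$. Clearing denominators on both sides gives an element $c=\sum_{i\le l}u_iav_i$, with $u_i,v_i\in\mathbb F_p\Gamma$, that is not a zero divisor. By duality $\mathbb F_p^\Gamma c=\mathbb F_p^\Gamma$. Hence $1=\operatorname{rk}(c)\le l\operatorname{rk}(a)$.

So (iii) holds for every $p$. A zero-dimensional compact abelian group is the product of its pro-$p$ parts, and Theorem C applies to each part. ∎

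## 7. Proof of Theorem D

### 7.1. Construction of the shifts $X(M)$

Fix finite fields $\mathbb F_p=L_0\subset L_1\subset\cdots$ with $[L_k:L_{k-1}]=k+1$. Let $q_k=|L_k|$, let $\operatorname{Tr}_k:L_k\to L_{k-1}$ be the trace, and let $L=\bigcup L_k$. Put
$$G_k=L_k\times L_k,\qquad\Lambda_k=G_1\oplus\dots\oplus G_k,\qquad\Lambda=\bigcup_k\Lambda_k\cong\bigoplus_{\mathbb N}\mathbb Z/p .$$

By a *filtered module* we mean a countable torsion $\mathbb F_p[t]$-module $M$ with submodules $M_0\subseteq M_1\subseteq\cdots$ whose union is $M$. Below, $\operatorname{Hom}$, $\dim$ and $\otimes$ are taken over $\mathbb F_p$.

Let $X(M)$ be the group of sequences $b=(b_k)_{k\ge0}$ of $\Lambda_k$-invariant functions $b_k:\Lambda\to\operatorname{Hom}(M_k,L_k)$ that satisfy
$$b_{k-1}\big(\lambda+(u,v)\big)(m)=b_{k-1}(\lambda)(m)+\operatorname{Tr}_k\big(u\,b_k(\lambda)(m)+v\,b_k(\lambda)(tm)\big) \tag{7.1}$$
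for all $k\ge1$, $\lambda\in\Lambda$, $(u,v)\in G_k$ and $m\in M_{k-1}$. This is a group shift over $\Lambda$. We extend each $b_k(\lambda)$ to an $L_k$-linear map on $L_k\otimes M_k$. Then (7.1) holds for all $m\in L_{k-1}\otimes M_{k-1}$.

**Lemma 8.**

*(a) Given $(b_j)_{j>k}$, the values of $b_k$ on a set of representatives of the cosets of $\Lambda_{k+1}$ are independent and uniform, and they determine $b_k$.*

*(b) Finitely supported points are dense in $X(M)$.*

*(c) If $m\in M_j$, $k\ge j$ and $b_k(0)(m)\ne0$, then $b_j(\lambda)(m)\ne0$ for more than a third of the $\lambda\in\Lambda_k$.*

*(d) If $\dim M_k=k$ for all $k$, then $h(X(M))=\sum_kk\log q_k/|\Lambda_{k+1}|<\infty$.*

*Proof.* (a) The function $b_{k+1}$ is constant on each coset of $\Lambda_{k+1}$, and the trace term in (7.1) is additive in $(u,v)$. So any choice of values at the representatives extends uniquely to a solution $b_k$. We can continue in the same way to all lower levels.

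(b) Given $b$ and $n$, set $b'_j=0$ for $j>n$. For $j\le n$, set $b'_j(\lambda+\gamma)=b_j(\lambda)$ when $\lambda\in\Lambda_n$ and $\gamma\in G_{n+1}$, and set $b'_j=0$ outside $\Lambda_{n+1}$. Then $b'\in X(M)$, and it agrees with $b$ on $\Lambda_n$ at all levels up to $n$.

(c) If $b_i(\lambda)(m)\ne0$, the right side of (7.1) at level $i$ is a nonconstant $L_{i-1}$-affine function of $u$. It vanishes for a proportion $1/q_{i-1}$ of the $u$. The claim follows by downward induction, because $\prod_{i\ge0}(1-1/q_i)>1/3$.

(d) The trace form is nondegenerate, so $b_0,\dots,b_j$ determine $b_k|_{M_j}$ for every $k>j$. Count patterns on $\Lambda_n$ using (a). The factor $(b_0,\dots,b_j)$ has entropy $\sum_k\min(j,k)\log q_k/|\Lambda_{k+1}|$. Let $j\to\infty$. ∎

### 7.2. Proof of isomorphism

**Lemma 9.** *Let $M$ and $M'$ be filtered modules that are isomorphic as modules, with $\dim M_k=\dim M'_k<\infty$ for all $k$. Then $X(M)\times\mathbb F_p^\Lambda$ and $X(M')\times\mathbb F_p^\Lambda$ are measurably isomorphic.*

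*Proof.* Identify the two modules, and let $N$ be this module with the filtration $N_k=M_k\cap M'_k$. Choose linear complements
$$M_k=N_k\oplus C_k,\qquad M'_k=N_k\oplus C'_k .$$
Then $\dim C_k=\dim C'_k$.

The finite group $\Lambda_{k+1}$ acts freely almost everywhere on $\mathbb F_p^\Lambda$. A Borel fundamental domain gives a set $R_k(\xi)\subset\Lambda$ of representatives of the cosets of $\Lambda_{k+1}$ that depends equivariantly on $\xi\in\mathbb F_p^\Lambda$.

For fixed $\xi$, consider the homomorphism
$$X(M)\longrightarrow X(N)\times\prod_k\operatorname{Hom}(C_k,L_k)^{R_k(\xi)}$$
given by restriction to the $N_k$ and evaluation at the representatives. We claim that it is bijective.

A point of the target prescribes $b_j$ on $N_j$ everywhere, and on all of $M_j$ at the representatives. Fix $k$, and choose $n\ge k$ with $M_k\subseteq N_n$. Then $b_n|_{M_k}$ is prescribed. Equation (7.1) and the values at the representatives successively determine $b_j|_{M_k}$ for $j=n-1,\dots,k$.

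On $N_j\cap M_k$ the result agrees with the given point of $X(N)$, since both obey the same recursion with the same values at the representatives. So the result does not depend on $n$, and the results for different $k$ are compatible. This proves the claim.

Do the same for $M'$, and identify $C_k$ with $C'_k$. We obtain isomorphisms of compact groups $X(M)\to X(M')$ that depend measurably and equivariantly on $\xi$. They preserve Haar measure, and together they give the required isomorphism. ∎

### 7.3. Proof of non-isomorphism

**Proposition 10.** *Let $M$ and $M'$ be filtered modules. Suppose that $X(M')$ is a measurable factor of $X(M)\times[0,1]^\Lambda$. Then there is a map $w:M'\to L\otimes M$ such that $w(td)=t\,w(d)$ for all $d$, and $w(d)\ne0$ whenever $d\ne0$.*

*Proof.* We call a point $(b,\xi)$ of the product a *source point*, and write $b'$ for its image. Fix $d\in M'_j$. For $k\ge j$, put $\beta'_k=b'_k(0)(d)$.

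*Step 1. There is a finite submodule $Q\subseteq M$ with the following property. Writing $\beta_k=b_k(0)|_Q$, for every large $k$ there is a function $g_k$ with*
$$\mathbb P\big(\beta'_k\ne g_k(\beta_k)\big)\le10^{-3}. \tag{7.2}$$

Choose a function $\phi$ that equals $b'_j(0)(d)$ outside a set of probability $10^{-5}$. We may take it to depend only on the values of $\xi$ and of the $b_i|_{Q\cap M_i}$, $i\le j_0$, on $\Lambda_{j_0}$. Here $Q\subseteq M_{j_0}$ is a finite submodule and $j_0\ge j$.

Let $k>j_0$. Applying $\phi$ at every site of $\Lambda_k$ gives a word $y$. For $a\in L_k$, let $Z_a$ be the set of words $(c_j(\lambda)(d))_{\lambda\in\Lambda_k}$, where $c\in X(M')$ and $c_k(0)(d)=a$. By Lemma 8(c), distinct sets $Z_a$ are at normalized Hamming distance greater than $1/3$.

Let $\hat a(y)$ be the unique $a$ with $\operatorname{dist}(y,Z_a)<1/10$, when it exists. By Markov's inequality, $\hat a(y)=\beta'_k$ with probability at least $1-10^{-4}$.

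Condition on $\zeta=(\beta_k,\beta_{k-1})$. By (7.1), this determines $b_{k-1}|_Q$ on $\Lambda_k$. By Lemma 8(a), the restrictions of $y$ to the $|G_k|$ cosets of $\Lambda_{k-1}$ are then independent. So for each nonempty $S\subseteq L_k$, the Efron–Stein inequality shows that
$$f_S(y)=\operatorname{dist}\Big(y,\bigcup_{a\in S}Z_a\Big)$$
has conditional variance at most $1/|G_k|$.

Take two source points that are conditionally independent given $\zeta$, with words $y$ and $\tilde y$. If $\hat a(y)$ and $\hat a(\tilde y)$ are defined and exactly one of them lies in $S$, then $|f_S(y)-f_S(\tilde y)|>1/10$. Average over a uniformly random $S$. The probability that the two values are defined and different is at most $400/|G_k|$.

The two copies of $\beta'_k$ therefore agree with probability at least $1-2\cdot10^{-4}-o(1)$. Hence $\beta'_k=g(\beta_k,\beta_{k-1})$ with at least this probability, for some function $g$.

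To remove the dependence on $\beta_{k-1}$, consider the $L_{k-1}$-linear map
$$\ell:L_k\to\operatorname{Hom}(Q,L_{k-1}),\qquad\ell(u)(m)=\operatorname{Tr}_k(u\beta_k(m)).$$
It is onto when $\beta_k$ sends a basis of $Q$ to elements that are linearly independent over $L_{k-1}$. This fails with probability at most $q_{k-1}^{\dim Q}/q_k$, which tends to zero.

Translate the source point by $-(u,0)$, with $u\in L_k$ uniform and independent. This preserves its law, fixes $\beta_k$ and $\beta'_k$, and replaces $\beta_{k-1}$ by $\beta_{k-1}+\ell(u)$. When $\ell$ is onto, the new value is uniform given the source point. So, up to an additional error $o(1)$, we may replace the second argument of $g$ by an independent uniform variable. Fixing a suitable value of this variable proves (7.2).

*Step 2. There is $w(d)\in L\otimes M$ such that, for all large $k$,*
$$\mathbb P\big(b'_k(0)(d)=b_k(0)(w(d))\big)\ge0.98. \tag{7.3}$$

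Put $\ell'(u)=\operatorname{Tr}_k(u\beta'_k)$. Apply (7.2) at level $k-1$ to the translated source point, and use (7.1). For each $u$, with probability at least $1-10^{-3}$,
$$g_{k-1}\big(\beta_{k-1}+\ell(u)\big)=\beta'_{k-1}+\ell'(u). \tag{7.4}$$
Call a source point *good* if $\ell$ is onto and (7.4) holds for at least nine tenths of the $u$. For large $k$, the good points have probability at least $0.98$.

At a good point, $\ell'$ vanishes on $\ker\ell$. Otherwise (7.4) would fail on at least half of each fiber of $\ell$. Hence $\ell'(u)=\ell(u)(w)$ for some $w\in L_{k-1}\otimes Q$. Moreover, $g_{k-1}$ agrees on nine tenths of its domain with an affine function whose linear part is $\beta\mapsto\beta(w)$.

Two distinct affine functions agree on at most half of the domain. So $w=w_{k-1}$ depends only on $g_{k-1}$, and not on the good point. Since $\ell(u)(w)=\operatorname{Tr}_k(u\beta_k(w))$ and the trace form is nondegenerate, we obtain $\beta'_k=\beta_k(w_{k-1})$ at every good point.

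Now $\beta_k$ is uniform. By (7.2), $g_k$ agrees with $\beta\mapsto\beta(w_{k-1})$ on a proportion at least $0.97$ of its domain. The same uniqueness of affine approximations gives $w_k=w_{k-1}$. This common value is $w(d)$.

*Step 3. The properties of $w$.* If $0\ne w\in L\otimes M$, then $b_k(0)(w)$ is uniform on $L_k$ for large $k$. So $w(d)$ is the only element that satisfies (7.3), even with $0.9$ in place of $0.98$. Likewise $b'_k(0)(d)$ is uniform if $d\ne0$, which shows that $w(d)\ne0$.

Finally, use (7.3) at level $k-1$, at the sites $0$ and $(0,v)$, with $v\in L_k$ uniform. Subtract the two identities and apply (7.1). With probability at least $0.96$,
$$\operatorname{Tr}_k\Big(v\big[b'_k(0)(td)-b_k(0)(t\,w(d))\big]\Big)=0 .$$
If the bracket is nonzero, this equation holds for at most half of the $v$. So the bracket vanishes with probability at least $0.92$. By uniqueness, $w(td)=t\,w(d)$. ∎

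### 7.4. Completion of the proof

A rooted forest defines an $\mathbb F_p[t]$-module. Its basis is the set of vertices, and $t$ sends a vertex to its parent and a root to zero. Let $M_\infty$ be the module of a single infinite ray $d_1,d_2,\dots$, so that $td_1=0$ and $td_{n+1}=d_n$.

For a tree $\mathcal T$, let $M_{\mathcal T}$ be the module of the forest made of infinitely many copies of $\mathcal T$. Put $M'_{\mathcal T}=M_{\mathcal T}\oplus M_\infty$.

Enumerate once and for all the possible vertices $(\mathbb N\times\mathbb N^{<\mathbb N})\sqcup\{d_1,d_2,\dots\}$, with parents before children. Filter each of the two modules by the spans of the first $k$ vertices of its forest. Put
$$Y_1=X(M_{\mathcal T})\times\mathbb F_p^\Lambda,\qquad Y_2=X(M'_{\mathcal T})\times\mathbb F_p^\Lambda .$$
The ordered bases identify both groups with group shifts over the fixed alphabet $\mathbb F_p\times\prod_kL_k^k\cong\mathbb F_p^{\mathbb N}$.

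The first $n$ vertices of each forest are locally constant functions of $\mathcal T$. So $Y_1$ and $Y_2$ depend continuously on $\mathcal T$. By Lemma 8, their finitely supported points are dense, and their entropy is a finite constant.

If $\Gamma=\bigoplus\mathbb Z/p$, identify $\Gamma$ with $\Lambda$. If $\Gamma$ is the lamplighter group, identify $\Lambda$ with the subgroup generated by the lamps at the positions $2^n$, $n\geq0$. A nontrivial translate of this set of positions meets it in a finite set. So in both cases, every $g\in\Gamma$ either centralizes $\Lambda$ or has $\Lambda\cap g\Lambda g^{-1}$ finite.

Let $\Phi_i(\mathcal T)$ be the co-induced shift
$$\Phi_i(\mathcal T)=\{y:\ (\lambda\mapsto y(g\lambda))\in Y_i\text{ for all }g\in\Gamma\}.$$
Its Haar measure is the product of the Haar measures over the left cosets of $\Lambda$. Co-induction preserves entropy, density of finitely supported points, and continuity in $\mathcal T$. It also preserves isomorphisms, which can be applied coset by coset.

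*Proof of part (a).* An infinite branch spans a copy of $M_\infty$ in the module of $\mathcal T$. This submodule is divisible, so it is a direct summand. Since $M_{\mathcal T}$ is a sum of infinitely many copies of the module of $\mathcal T$, we get $M_{\mathcal T}\cong M'_{\mathcal T}$. By Lemma 9, $Y_1$ and $Y_2$ are isomorphic. Hence so are $\Phi_1(\mathcal T)$ and $\Phi_2(\mathcal T)$. ∎

*Proof of part (b).* Suppose that $\Phi_2(\mathcal T)$ is a factor of $\Phi_1(\mathcal T)$, and restrict both actions to $\Lambda$. Then $X(M'_{\mathcal T})$ is a factor of the restriction of $\Phi_1(\mathcal T)$.

That restriction is a product over the orbits of $\Lambda$ on $\Gamma/\Lambda$. A coset $g\Lambda$ with $g$ centralizing $\Lambda$ contributes a copy of $Y_1$.

Every other orbit has finite stabilizers and contributes a factor of a Bernoulli shift. To see this, attach to each $\lambda\in\Lambda$ an independent point of $Y_1$ and an independent uniform label in $[0,1]$. Each coset in the orbit equals $\lambda g\Lambda$ for only finitely many $\lambda$. Fill that coset with the point attached to the $\lambda$ of smallest label, using $\lambda g$ as its origin. This rule is equivariant and produces the correct law.

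It follows that $X(M'_{\mathcal T})$ is a factor of $X(M)\times[0,1]^\Lambda$, where $M$ is the direct sum of countably many copies of the filtered module $M_{\mathcal T}$. This $M$ is again the module of a forest of copies of $\mathcal T$.

Proposition 10 gives elements $w_n=w(d_n)\in L\otimes M$ with $w_1\ne0$ and $tw_{n+1}=w_n$. Every vertex in the support of $w_n$ therefore has a child in the support of $w_{n+1}$. Starting from a vertex in the support of $w_1$, we obtain an infinite branch of $\mathcal T$. This proves (b) and completes the proof of Theorem D. ∎
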